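\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\clip}{\mathrm{clip}}

\title{\bf Fast Private Data Release Is Equivalent to Fast Online Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which classes of statistical queries can be answered interactively, in polynomial time, under differential privacy. The standard way to beat independent noise is to run an online learning algorithm for the class. We show that when a query may apply a different predicate to each row, every other way can be converted into this one. Any private mechanism that answers $\tilde O(n^2)$ such queries on $n$ rows yields a no-regret learner with horizon $\tilde O(n^2)$, with polynomial overhead in time and advice. The reduction uses no assumption and matches the known reduction in the other direction. It applies to ordinary queries from any class that can branch on a row's index, and so it determines when general-purpose fast mechanisms exist. It also shows that a fast mechanism which slightly beats independent noise can be amplified to answer exponentially many adaptive queries. Finally, under the standard hypothesis that random XOR systems are hard to refute, the number of rows that fast mechanisms need for row-wise conjunctions of even width $w$ on $d$ attributes is $d^{w/4\pm o(1)}$, although $\tilde O(\sqrt d)$ rows suffice in exponential time.
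\end{abstract}

\section{Introduction}

A curator holds $n$ records from a universe $\X$, typically $\{0,1\}^d$, and must answer a stream of statistical queries about them while preserving differential privacy. Adding independent noise to each answer is fast, and it remains accurate for about $n^2$ queries. The private multiplicative weights mechanism \cite{HR10} remains accurate for exponentially many queries, but its running time is at least $|\X|$. If one-way functions exist, no mechanism for arbitrary queries has both advantages \cite{Ull13}. One must therefore ask which \emph{classes} of queries have mechanisms that are fast and also beat independent noise.

Blum and Roth \cite{BR13} gave such a mechanism for sparse queries, and they left the search for other classes as their main open question. Their method was to find a fast online learning algorithm for the class and pass it to the reduction of Gupta, Roth and Ullman \cite{GRU12}. This method appears wasteful. An online learner must predict without seeing its target, whereas the curator sees the whole database. One might hope to use that access to release classes that nobody can learn.

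In this paper we show that the hope is unfounded for \emph{row-wise} queries. A row-wise query from a class $\Q$ names a function $q_i\in\Q\cup\{0\}$ for each row $i$ and asks for $\frac1n\sum_i q_i(x_i)$. An \emph{ordinary} query is the case $q_1=\dots=q_n$. Queries that refer to row indices go back to the first papers on the subject \cite{DN03,BDMN05}. For many classes the distinction does not matter, since the index can be stored in the row. A row-wise combination of circuits, decision trees or sparse queries is again a circuit, a decision tree or a sparse query, larger by a polynomial factor. In particular, every general-purpose mechanism answers row-wise queries.

\subsection{Results}

An online learner for $\Q$ sees queries one at a time and predicts a label for each. It has \emph{horizon} $T$ if, over any $T$ rounds, its average error is at most a small constant more than that of the best record $x\in\X$, where $x$ predicts $q(x)$ on query $q$. Throughout, ``fast'' means polynomial time with polynomial advice.

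\begin{theorem}[Informal, some parameters hidden]\label{thm:inf1}
Let $\Q$ be any class of queries.
\begin{enumerate}
\item If $\Q$ has a fast online learner with horizon $T$, then a fast private mechanism answers $k$ adaptively chosen row-wise queries on $O(\sqrt T\log k)$ rows.
\item If a fast private mechanism answers $\tilde O(n^2)$ row-wise queries on $n$ rows, then $\Q$ has a fast online learner with horizon $\tilde O(n^2)$.
\end{enumerate}
\end{theorem}

The first part is a short application of \cite{GRU12}. The second part is our main result. Together they show that if $T$ is the least horizon of a fast learner, then the least number of rows on which a fast mechanism answers $k$ queries is $\sqrt{\min(k,T)}$, up to logarithmic factors and a constant-factor change in accuracy. The statement holds for worst-case databases and assumes nothing about complexity classes. The number of queries in the second part is the least possible up to a logarithm, since independent noise handles about $n^2$ queries from any class.

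Applying the two parts in succession gives a statement that does not mention learning.

\begin{theorem}[Informal, some parameters hidden]\label{thm:inf2}
Suppose a fast mechanism answers $\tilde O(n^2)$ non-adaptively chosen row-wise queries from $\Q$ on $n$ rows, with $\epsilon=1$ and $\delta$ a small multiple of $1/n$. Then for all $k,\epsilon,\delta$, a fast $(\epsilon,\delta)$-private mechanism answers $k$ adaptively chosen row-wise queries from $\Q$ on $\tilde O(n)\cdot\log k\cdot\log(1/\delta)/\epsilon$ rows.
\end{theorem}

There is thus no intermediate regime in which fast mechanisms can answer, say, $n^3$ queries and no more. For circuits we obtain a necessary and sufficient condition for fast general-purpose release of ordinary queries (Corollary~\ref{cor:circuits}). If running time is ignored, we find that the cost of row-wise release over an infinite universe is the square root of the dual Littlestone dimension (Corollary~\ref{cor:ldim}).

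Because the equivalence loses only logarithms, it transfers exact exponents.

\begin{theorem}[Informal]\label{thm:inf3}
Fix an even $w\ge4$ and a sufficiently small constant error. Fast mechanisms answer polynomially many row-wise conjunctions of width $w$ over $\{0,1\}^d$ on $\tilde O(d^{w/4})$ rows. If random $w$-XOR systems with $d^{w/2-\gamma}$ equations are hard to refute for every $\gamma>0$, the exponent $w/4$ cannot be improved.
\end{theorem}

The same hypothesis gives lower bounds for ordinary queries. Fast mechanisms need $D^{1-o(1)}$ rows for ordinary conjunctions over $D$ attributes as the error tends to zero, whereas $\tilde O(\sqrt D)$ rows suffice in exponential time. No polynomial number of rows suffices for ordinary decision trees of logarithmic depth.

The results have two limitations. First, the learner we construct uses advice. Second, we do not settle the complexity of \emph{ordinary} conjunctions of constant width. Some hypothesis like the row-wise one is needed for Theorem~\ref{thm:inf1}: thresholds on the real line have no online learner at all, yet ordinary threshold queries have a fast private mechanism \cite{BSU17}.

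\subsection{Techniques}

Call a labeled sequence of queries \emph{correlated} if some record predicts its labels noticeably well. We take $n$ correlated sequences, put their $n$ records in a database, and let row $j$ be queried by sequence $j$. In each round we choose a hidden bias $r$ and give each row a random sign whose mean is $r$ times that row's label. The true answer to the signed query is then proportional to $r$. An accurate mechanism must track $r$, so its answers are correlated with the label-weighted sign of a typical row. This is the fingerprinting argument.

By privacy, the correlation survives with noticeable probability when that row's record is removed. Without the record, the mechanism can be run by a learner who does not know it. In each round the learner tries both signs for its own row and outputs the difference between the two answers. This difference predicts the label.

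So far we have predicted only a random one of the $n$ sequences, and only with the other $n-1$ in hand. A learner must handle every sequence. The argument works for every distribution on correlated sequences, so the minimax theorem gives a polynomial-size list of advice strings such that every correlated sequence is predicted by a noticeable fraction of the list. Each of these predictors has an advantage of order $1/n$, and may do arbitrarily badly on other sequences. We combine them by a betting strategy and scale the result up by a factor of order $n$. This gives small regret, but with predictions far outside $[0,1]$. A final boosting step brings the predictions back into range. The last two steps increase the running time, but they do not increase the horizon beyond $\tilde O(n^2)$, which is why the equivalence is tight.

\subsection{Related Work}

Mechanisms for exponentially many queries began with \cite{BLR08,DNRRV09}. They were made interactive in \cite{RR10,HR10}, and \cite{GRU12} isolated the role of online learning in them.

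The closest earlier work is Ullman's hardness theorem \cite{Ull13}, which builds on the connection with traitor tracing in \cite{DNRRV09}. It encrypts a fingerprinting code under keys stored in the rows and shows that $n^{2+o(1)}$ queries are hard. Under a stronger assumption, this holds even for queries computed by constant-depth circuits. Our first step follows that template, with correlated sequences in place of an encryption scheme. Our calculation with a random bias is a form of the fingerprinting lemma \cite{Tar03,BUV14,SU15,DSSUV15}. Ullman's argument shows that a fast mechanism breaks particular cryptographic constructions on average. We show that it yields a worst-case learner for any class, which is strong enough to rebuild the mechanism. Hardness results for non-interactive release appear in \cite{UV11,KMUZ16,KMUW18}.

For PAC learning, privacy and online learnability are equivalent when running time is ignored \cite{ALMM19,BLM20}; see \cite{MY26,ST26} for recent quantitative bounds. With running time included, that equivalence fails in both directions under cryptographic assumptions \cite{Bun20,BCD24}. Efficient reductions to online learning are known from PAC learners with pure privacy \cite{GHM19} and from a restricted kind of oracle-efficient private learner \cite{NRW19}. We know of no earlier such reduction from query release.

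Using the minimax theorem to choose companion inputs as advice is an idea from Drucker's work on instance compression \cite{Dru15}, and the sparsification of the resulting strategy is as in \cite{LY94}. Our last step is the online agnostic boosting method of Brukhim, Chen, Hazan and Moran \cite{BCHM20}. We prove the versions we need.

Fast algorithms for conjunctions are given in \cite{TUV12,CTUW14,DNT15}. In particular, Dwork, Nikolov and Talwar \cite{DNT15} release ordinary conjunctions of even width $w$ from $\tilde O(d^{w/4})$ rows. Theorem~\ref{thm:inf3} shows, conditionally, that their exponent is optimal for row-wise queries.

\section{Preliminaries}

A \emph{query class} $\Q$ is a set of functions $q:\X\to[0,1]$. We always assume that it contains the zero function. When running time matters, records are described by $d$ bits and members of $\Q$ by $\ell$ bits. A \emph{database} is a tuple $D=(x_1,\dots,x_n)\in\X^n$. A \emph{row-wise query} is a tuple $\mathbf q=(q_1,\dots,q_n)\in\Q^n$, and its value is
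\[
\mathbf q(D)=\frac1n\sum_{j=1}^n q_j(x_j).
\]
It is \emph{ordinary} if all the $q_j$ are equal. A row-wise query is the same thing as an ordinary linear query on the records $(j,x_j)$ in the universe $[n]\times\X$. We write $\clip(u)$ for the point of $[0,1]$ nearest to $u$.

\subsection{Utility}

An interactive mechanism holds $D$ and answers each query before it receives the next. An analyst is \emph{oblivious} if its queries are fixed in advance, and \emph{adaptive} if they may depend on earlier answers.

\begin{definition}[Accuracy]
A mechanism is \emph{$(\alpha,\beta)$-accurate for $k$ queries} if, for every database and every analyst asking $k$ queries, with probability at least $1-\beta$ all the answers are within $\alpha$ of the true values.
\end{definition}

We may assume that the answers lie in $[0,1]$. An algorithm has \emph{size} $s$ if its entire interaction takes time at most $s$ and uses at most $s$ bits of advice.

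\subsection{Differential Privacy}

Two databases are \emph{neighbors} if they differ in one coordinate.

\begin{definition}[Differential Privacy \cite{DMNS06}]
A mechanism $\M$ is \emph{$(\epsilon,\delta)$-private} if for all neighbors $D,D'$, every analyst, and every set $S$ of transcripts,
\[
\Pr[\M(D)\in S]\le e^\epsilon\Pr[\M(D')\in S]+\delta .
\]
\end{definition}

The mechanisms we construct are private and accurate against adaptive analysts. The mechanisms we start from need only be private and accurate against oblivious ones.

\subsection{Online Learning}

\begin{definition}[Online Learner]
In round $t$, a deterministic learner receives $q_t\in\Q$, outputs $p_t\in[0,1]$, and then receives a label $\sigma_t\in\{-1,1\}$. It is a \emph{$(T,\alpha)$-learner for $\Q$} if for every sequence of $T$ queries and labels and every $x\in\X$,
\[
\sum_{t=1}^T\sigma_t\,\bigl(q_t(x)-p_t\bigr)\le\alpha T .
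\]
\end{definition}

With $b_t=(1+\sigma_t)/2$, the left side equals $\sum_t|p_t-b_t|-\sum_t|q_t(x)-b_t|$. This is the usual regret in agnostic online learning, where the hypotheses are the records.

\section{A Mechanism from an Online Learner}

An \emph{iterative database construction} (IDC) is a deterministic procedure that keeps a state, from which it can estimate the value of any query. It is updated by giving it a query together with the sign of the true value minus the estimate. It has \emph{bound $B$ at scale $\alpha$} if, for every database, every sequence of updates on queries whose error is at least $\alpha$ has length at most $B$. (In \cite{GRU12} an update supplies a number at distance less than $\alpha$ from the true value. That number determines the sign.)

\begin{theorem}[\cite{GRU12}; see also {\cite[Theorem 3.3]{BR13}}]\label{thm:gru}
There is an absolute constant $C$ with the following property. Suppose a class of linear queries has an IDC with bound $B$ at scale $\alpha$. For all $k$ and $0<\epsilon,\delta,\beta<1$, there is an $(\epsilon,\delta)$-private mechanism that is $(C\alpha,\beta)$-accurate for $k$ adaptive queries whenever
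\[
n\ge\frac{C\sqrt B\,\log(4/\delta)\log(k/\beta)}{\epsilon\alpha}.
\]
Its time per query is dominated by one estimate, one update, and one evaluation of the query on the database.
\end{theorem}

\begin{theorem}\label{thm:upper}
Suppose $\Q$ has a $(T,\alpha)$-learner. Then there is an $(\epsilon,\delta)$-private mechanism that is $(O(\alpha),\beta)$-accurate for $k$ adaptive row-wise queries from $\Q$ whenever
\[
n\ge\frac{C\sqrt T\,\log(4/\delta)\log(k/\beta)}{\epsilon\alpha}.
\]
Its time per query is polynomial in $n$, the size of the learner, and the time to evaluate a member of $\Q$.
\end{theorem}

\begin{proof}
Keep one copy of the learner for each row. To estimate $\mathbf q$, let $p_j$ be the prediction that copy $j$ would make on $q_j$, and return $\frac1n\sum_jp_j$ without changing any copy. To update with sign $\sigma$, let every copy $j$ play one round with query $q_j$ and label $\sigma$.

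Suppose there were $T$ updates on queries $\mathbf q_1,\dots,\mathbf q_T$, each with error at least $2\alpha$. Then
\[
2\alpha T\le\sum_{t=1}^T\sigma_t\Bigl(\mathbf q_t(D)-\frac1n\sum_jp_{j,t}\Bigr)
=\frac1n\sum_j\sum_{t=1}^T\sigma_t\bigl(q_{j,t}(x_j)-p_{j,t}\bigr)\le\alpha T,
\]
which is impossible. So this IDC has bound $T$ at scale $2\alpha$, and Theorem~\ref{thm:gru} applies.
\end{proof}

\subsection{Applications to Conjunctions}

A conjunction of \emph{width} $w$ on $\{0,1\}^d$ is the AND of $w$ literals. We use the following special case of a theorem of Hazan, Kale and Shalev-Shwartz \cite{HKS12}. Suppose an entry of an $m\times m$ matrix is named in each round and must be predicted under absolute loss. Then a deterministic polynomial-time algorithm has regret $O(\sqrt{Tm\log m})$ against all positive semidefinite matrices with entries in $[0,1]$.

\begin{corollary}\label{cor:conjupper}
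Fix an even $w$ and $\alpha>0$. There is an $(\epsilon,\delta)$-private mechanism, with time $\poly(n,d)$ per query, that is $(\alpha,\beta)$-accurate for $k$ adaptive row-wise conjunctions of width $w$ on
\[
n=O\bigl(d^{w/4}\sqrt{\log d}\,\log(4/\delta)\log(k/\beta)/\epsilon\bigr)
\]
rows.
\end{corollary}

\begin{proof}
Let $u(x)$ list the values on $x$ of the $m\le(2d)^{w/2}$ conjunctions of width $w/2$. Each conjunction of width $w$ is a fixed entry of the positive semidefinite matrix $u(x)u(x)^\top$. On the zero query the learner predicts $0$. For any constant $\alpha'>0$ this gives a fast $(O(m\log m),\alpha')$-learner. Now apply Theorem~\ref{thm:upper}.
\end{proof}

For comparison, multiplicative weights over all $2^d$ records has horizon $O(d)$, so $\tilde O(\sqrt d)$ rows suffice in exponential time.

\section{An Online Learner from a Mechanism}

We now prove the converse.

\begin{theorem}\label{thm:main}
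Let $\Q$ be finite, let $1/\alpha$ be an integer, and let $T$ be an integer with
\[
T\ge T_0(n,\alpha):=\frac{128\,n^2}{\alpha^3}\ln\frac{160\,n}{\alpha}.
\]
Suppose a mechanism $\M$ on $n$ rows is $(1,\frac{\alpha}{8n})$-private and $(\alpha,\alpha)$-accurate for $2T$ row-wise queries from $\Q$, against oblivious analysts. Then $\Q$ has a $(T,12\alpha)$-learner. If $\M$ has size $s$, the learner has size $\poly(s,T,d,\ell)$.
\end{theorem}

Throughout the proof we set
\[
\theta=\frac{\alpha}{4n},\qquad G=\frac{17n}{\alpha},\qquad J=\frac{G^2}{\alpha^2}.
\]
In this notation, the assumption on $T$ says that
\begin{equation}\label{eq:T}
\frac{\theta^2T}{8}\ \ge\ \frac1\alpha\ln\frac{40}{\theta}.
\end{equation}
The last step of the proof needs fractional labels, so we allow them from the start. Let $Y$ be the set of multiples of $1/J$ in $[-1,1]$.

\begin{definition}[Sequences and Predictors]
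A \emph{sequence} is a tuple $\omega=(q_1,y_1,\dots,q_T,y_T)$ with $q_t\in\Q$ and $y_t\in Y$. It is \emph{correlated} if some $x\in\X$ has $\sum_ty_tq_t(x)\ge9\alpha T$. In that case we fix one such record and call it $x(\omega)$. We write $\Omega$ for the finite set of correlated sequences.

A \emph{predictor} is a deterministic rule that maps $(q_1,y_1,\dots,q_{t-1},y_{t-1},q_t)$ to a number $h_t\in[-1,1]$. It \emph{wins} on $\omega$ if $\sum_ty_th_t\ge\theta T$.
\end{definition}

Fix a distribution $\mu$ on $\Omega$, and consider the following oblivious analyst.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{The experiment.} Draw $\omega_1,\dots,\omega_n$ independently from $\mu$, and write $\omega_j=(q_{j,t},y_{j,t})_{t\le T}$. Let $D=(x(\omega_1),\dots,x(\omega_n))$. For $t=1,\dots,T$:
\begin{enumerate}
\item Draw $r_t$ uniformly from $[-\frac12,\frac12]$.
\item For each row $j$, independently draw $s_{j,t}\in\{-1,1\}$ with mean $r_ty_{j,t}$.
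\item Ask the row-wise query that is $q_{j,t}$ on the rows with $s_{j,t}=1$ and zero on the others. Then ask the corresponding query for the rows with $s_{j,t}=-1$. Let $a_t\in[-1,1]$ be the first answer minus the second.
\end{enumerate}
Define
\[
\varphi_{j,t}=\frac{s_{j,t}\,y_{j,t}}{1+s_{j,t}\,r_t\,y_{j,t}}\in[-2,2],
\qquad Z_j=\sum_{t=1}^Ta_t\varphi_{j,t}.
\]
\end{minipage}}
\end{center}

We first use accuracy to show that the scores $Z_j$ are large on average.

\begin{lemma}\label{lem:score}
When $\M$ is run on $D$, we have $\sum_j\E[Z_j]\ge\alpha T$.
\end{lemma}

\begin{proof}
Fix $\omega_1,\dots,\omega_n$ and a round $t$. Write $D=(x_1,\dots,x_n)$, and let
\[
c_t=\frac1n\sum_jy_{j,t}\,q_{j,t}(x_j),\qquad F(r)=\E[a_t\mid r_t=r].
\]
For any fixed queries, each answer has expected absolute error at most $2\alpha$. The difference of the two true values in round $t$ is $\frac1n\sum_js_{j,t}q_{j,t}(x_j)$, whose mean given $r_t=r$ is $rc_t$. Hence $|F(r)-rc_t|\le4\alpha$ for every $r$.

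The number $a_t$ depends on $r_t$ only through the signs of round $t$. Those signs have joint probability $\prod_j\frac12(1+s_{j,t}\,r\,y_{j,t})$, and the derivative of its logarithm with respect to $r$ is $\sum_j\varphi_{j,t}$. Therefore $F'(r)=\sum_j\E[a_t\varphi_{j,t}\mid r_t=r]$. Integrating over $r$,
\[
\sum_j\E[a_t\varphi_{j,t}]=F(\tfrac12)-F(-\tfrac12)\ge c_t-8\alpha .
\]
Every $\omega_j$ is correlated, so $\sum_tc_t\ge9\alpha T$. Summing over $t$ proves the lemma.
\end{proof}

We next use privacy to remove one record and obtain a predictor.

\begin{lemma}\label{lem:weak}
For every distribution $\mu$ on $\Omega$, some predictor of size $\poly(s,T,d,\ell)$ wins on $\omega\sim\mu$ with probability at least $\theta/10$.
\end{lemma}

\begin{proof}
Draw $i$ uniformly from $[n]$. By Lemma~\ref{lem:score}, $\E[Z_i]\ge4\theta T$. Since $Z_i\le2T$, it follows that $\Pr[Z_i\ge2\theta T]\ge\theta$.

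Let $D'$ be $D$ with row $i$ replaced by a fixed record. Run $\M$ on $D'$, with the analyst unchanged. Once $i$ and all the analyst's random choices are fixed, the queries are fixed and $Z_i$ is a function of the answers. We may therefore apply privacy, with $\delta=\theta/2$, and average over those choices. In the run on $D'$ this gives
\begin{equation}\label{eq:dummy}
\Pr[Z_i\ge2\theta T]\ge\frac{\theta-\theta/2}{e}=\frac{\theta}{2e}.
\end{equation}
The rest of the proof concerns this run.

Generate the signs of row $i$ from independent uniform variables $U_t\in[0,1]$, by setting $s_{i,t}=1$ exactly when $U_t\le(1+r_ty_{i,t})/2$. Let the \emph{seed} consist of $i$, the sequences and signs of the other rows, all the $r_t$ and $U_t$, and the coins of $\M$. The seed is independent of $\omega_i$, and it determines $D'$.

Each seed defines a predictor, which treats its input sequence as $\omega_i$. On receiving $q_t$, it knows the earlier labels, and hence all the signs of the earlier rounds. It runs $\M$ on $D'$ through round $t$ twice, once with $s_{i,t}=1$ and once with $s_{i,t}=-1$. Let $a_t^+$ and $a_t^-$ be the two resulting values of $a_t$. The predictor outputs
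\[
h_t=\frac{a_t^+-a_t^-}{2}.
\]
The pair $(r_t,U_t)$ is used only to define a threshold function from $Y$ to $\{-1,1\}$, which has a short description. So the predictor has the stated size.

Condition on everything except $U_1,\dots,U_T$, and write $y=y_{i,t}$. The numbers $a_t^\pm$ are determined by $U_1,\dots,U_{t-1}$, and
\[
\E[a_t\varphi_{i,t}\mid U_1,\dots,U_{t-1}]
=\frac{1+r_ty}{2}\cdot\frac{a_t^+\,y}{1+r_ty}-\frac{1-r_ty}{2}\cdot\frac{a_t^-\,y}{1-r_ty}
=y\,h_t .
\]
Each $a_t\varphi_{i,t}$ lies in $[-2,2]$. By the Azuma--Hoeffding inequality and \eqref{eq:T},
\[
\Pr\Bigl[Z_i-\sum_ty_{i,t}h_t\ge\theta T\Bigr]\le e^{-\theta^2T/8}\le\frac{\theta}{40}.
\]
Combining this with \eqref{eq:dummy}, the predictor wins on $\omega_i$ with probability at least $\frac{\theta}{2e}-\frac{\theta}{40}\ge\frac{\theta}{10}$. Since $\omega_i\sim\mu$ is independent of the seed, some fixed seed does at least this well.
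\end{proof}

The next lemma removes the distribution. It gives small regret on every sequence, at the price of large predictions.

\begin{lemma}\label{lem:unbounded}
There is a deterministic online rule of size $\poly(s,T,d,\ell)$, with outputs $g_t\in[-4/\theta,4/\theta]$, such that for every sequence and every $x\in\X$,
\[
\sum_ty_t\bigl(q_t(x)-g_t\bigr)\le10\alpha T .
\]
\end{lemma}

\begin{proof}
If $\Omega$ is empty, take $g_t=0$. Otherwise, consider the zero-sum game in which one player picks a predictor arising from a seed, the other picks $\omega\in\Omega$, and the first player scores when the predictor wins. The game is finite, since only a predictor's set of wins matters. By Lemma~\ref{lem:weak} and the minimax theorem, there is a distribution on predictors under which every $\omega\in\Omega$ is won with probability at least $\theta/10$.

Draw $N=\lceil(100/\theta)\ln(2|\Omega|)\rceil$ predictors from this distribution. By the Chernoff bound, a given $\omega\in\Omega$ is won by less than a $\theta/20$ fraction of them with probability at most $e^{-N\theta/80}<1/|\Omega|$. So we can fix predictors $h^1,\dots,h^N$ such that every $\omega\in\Omega$ is won by at least a $\theta/20$ fraction. They form the advice. Their number is polynomial because $\ln|\Omega|\le T\ln(|\Q|\,|Y|)$.

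Put $\eta=\theta/2$ and define
\[
W^j_t=\prod_{\tau\le t}\bigl(1+\eta\,y_\tau h^j_\tau\bigr),\qquad
W_t=1+\frac1N\sum_jW^j_t,\qquad
\hat h_t=\frac{\frac1N\sum_jW^j_{t-1}h^j_t}{W_{t-1}} .
\]
Then $|\hat h_t|\le1$, $W_0=2$, and $W_t=W_{t-1}(1+\eta\,y_t\hat h_t)$. We output $g_t=(4/\theta)\hat h_t$. Since $\ln(1+z)\le z$,
\begin{equation}\label{eq:wealth}
\sum_ty_tg_t\ \ge\ \frac{8}{\theta^2}\ln\frac{W_T}{2}.
\end{equation}

Suppose the sequence is not correlated. Then $\sum_ty_tq_t(x)<9\alpha T$ for every $x$. Since $W_T\ge1$, inequalities \eqref{eq:wealth} and \eqref{eq:T} give $\sum_ty_tg_t\ge-8\theta^{-2}\ln2\ge-\alpha T$, as required.

Suppose the sequence is correlated. We have $\ln(1+z)\ge z-z^2$ for $|z|\le\frac12$, so each winning predictor has $\ln W^j_T\ge\eta\theta T-\eta^2T=\theta^2T/4$. By \eqref{eq:T},
\[
\ln\frac{W_T}{2}\ge\frac{\theta^2T}{4}-\ln\frac{40}{\theta}\ge\frac{\theta^2T}{8}.
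\]
Now \eqref{eq:wealth} gives $\sum_ty_tg_t\ge T\ge\sum_ty_tq_t(x)$ for every $x$.

All of these quantities are rationals of polynomial length, so they can be computed exactly.
\end{proof}

It remains to bring the predictions into $[0,1]$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round the outputs of the rule in Lemma~\ref{lem:unbounded} to the nearest multiple of $\alpha$. They stay in $[-4/\theta,4/\theta]$, and the regret is now at most $11\alpha T$. The learner runs $J$ copies of this rule. In round $t$ it gives $q_t$ to every copy, receives $g_t^1,\dots,g_t^J$, and predicts
\[
p_t=\clip(\bar g_t),\qquad\text{where }\ \bar g_t=\frac1J\sum_jg_t^j .
\]
On receiving $\sigma_t$, it sets $b_t=(1+\sigma_t)/2$ and computes
\[
z_t^j=\sigma_tg_t^j-b_t,\qquad
\lambda_t^1=0,\qquad
\lambda_t^{j+1}=\clip\Bigl(\lambda_t^j-\frac{\alpha}{G^2}\,z_t^j\Bigr).
\]
It gives copy $j$ the label $\sigma_t\lambda_t^j$. Each $z_t^j$ is a multiple of $\alpha$, so each $\lambda_t^j$ is a multiple of $1/J$ and this label lies in $Y$. Also $|z_t^j|\le4/\theta+1\le G$.

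Fix $t$, and drop it from the notation. The numbers $\lambda^j$ follow projected gradient descent. For every $\lambda\in[0,1]$,
\[
(\lambda^{j+1}-\lambda)^2\le(\lambda^j-\lambda)^2-\frac{2\alpha}{G^2}(\lambda^j-\lambda)z^j+\frac{\alpha^2}{G^2}.
\]
Summing over $j$ gives $\sum_j(\lambda^j-\lambda)z^j\le\frac{G^2}{2\alpha}+\frac{\alpha J}{2}=\alpha J$. Taking $\lambda=0$ and $\lambda=1$,
\begin{equation}\label{eq:ogd}
\frac1J\sum_j\lambda^jz^j\ \le\ \min(0,\,\sigma\bar g-b)+\alpha\ \le\ \sigma p-b+\alpha .
\end{equation}
The second inequality says that $\min(0,\bar g-1)\le\clip(\bar g)-1$ when $\sigma=1$, and that $\min(0,-\bar g)\le-\clip(\bar g)$ when $\sigma=-1$.

Now fix $j$ and $x\in\X$. The guarantee for copy $j$ holds for every sequence of labels in $Y$, so
\[
\sum_t\lambda_t^jz_t^j\ \ge\ \sum_t\lambda_t^j\bigl(\sigma_tq_t(x)-b_t\bigr)-11\alpha T
\ \ge\ \sum_t\bigl(\sigma_tq_t(x)-b_t\bigr)-11\alpha T .
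\]
The last step uses $\sigma_tq_t(x)-b_t\le0$ and $\lambda_t^j\le1$. Average this over $j$ and compare with the sum of \eqref{eq:ogd} over $t$. The result is $\sum_t\sigma_t(q_t(x)-p_t)\le12\alpha T$. Since $J\le\poly(T)$, the size is as claimed.
\end{proof}

\subsection{Applications to General Query Classes}

Theorems~\ref{thm:main} and~\ref{thm:upper} combine to give the formal version of Theorem~\ref{thm:inf2}.

\begin{corollary}\label{cor:amplify}
Suppose $\M$ satisfies the hypotheses of Theorem~\ref{thm:main} with $T=\lceil T_0(n,\alpha)\rceil$. Then for all $k$ and $0<\epsilon,\delta,\beta<1$, there is an $(\epsilon,\delta)$-private mechanism that is $(O(\alpha),\beta)$-accurate for $k$ adaptive row-wise queries from $\Q$ on
\[
n'=O\left(\frac{n\sqrt{\log(2n/\alpha)}\;\log(4/\delta)\log(k/\beta)}{\epsilon\,\alpha^{5/2}}\right)
\]
rows. Its advice, and its time per query apart from evaluating that query, are $\poly(s,n',d,\ell)$.
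\end{corollary}

For general-purpose mechanisms, the equivalence concerns ordinary queries only.

\begin{corollary}\label{cor:circuits}
Let $\Q_{d,\ell}$ be the class of Boolean circuits of size $\ell$ on $\{0,1\}^d$. The following are equivalent, where each statement is asserted for every constant $\alpha>0$ and all $d$ and $\ell$.
\begin{enumerate}
\item For some polynomial $n=n(d)\ge d$, a $(1,1/n^2)$-private mechanism of size $\poly(d,\ell)$ is $(\alpha,\alpha)$-accurate for $n^3$ ordinary queries from $\Q_{d,\ell}$ on $n$ rows.
\item $\Q_{d,\ell}$ has a $(\poly(d),\alpha)$-learner of size $\poly(d,\ell)$.
\item For all $k,\epsilon,\delta,\beta$, an $(\epsilon,\delta)$-private mechanism is $(\alpha,\beta)$-accurate for $k$ adaptive ordinary queries from $\Q_{d,\ell}$ on any $n\ge\poly(d)\log(4/\delta)\log(k/\beta)/\epsilon$ rows. Its advice and its time per query are $\poly(n,d,\ell)$.
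\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:upper} shows that (2) implies (3), and (1) is a special case of (3). Assume (1). By adding unused attributes we may take $d$ large. Use the mechanism for dimension $2d$, with $n=n(2d)$, and store each row's index in its last $d$ bits. A row-wise query from $\Q_{d,\ell}$ is then an ordinary circuit of size $O(n(\ell+d))$. For large $d$ we have $n^3\ge2\lceil T_0(n,\alpha)\rceil$ and $1/n^2\le\alpha/(8n)$, so Theorem~\ref{thm:main} gives (2).
\end{proof}

Theorem~\ref{thm:main} also applies when running time is unlimited. The \emph{dual Littlestone dimension} of a Boolean class is the largest depth of a complete binary tree, with a query at each internal node, such that every root-to-leaf sequence of query values is realized by some record.

\begin{corollary}\label{cor:ldim}
Let $\Q$ be a Boolean class on any universe, with dual Littlestone dimension $L\le\infty$. Every $(1,\frac1{200n})$-private mechanism that is $(\frac1{25},\frac1{25})$-accurate for $k$ row-wise queries from $\Q$ has $n=\tilde\Omega\bigl(\sqrt{\min(k,L)}\bigr)$. This is optimal up to factors polylogarithmic in $k$.
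\end{corollary}

\begin{proof}
Let $T=\lceil T_0(n,\frac1{25})\rceil$, and suppose $T\le\min(k/2,L)$. Restrict $\Q$ to the queries of such a tree of depth $T$. Theorem~\ref{thm:main} gives a $(T,\frac{12}{25})$-learner. Walk down the tree against it. If $p_t\le\frac12$, give the label $1$ and follow the edge with value $1$. Otherwise give the label $-1$ and follow the edge with value $0$. A record realizing the resulting path has $\sigma_t(q_t(x)-p_t)\ge\frac12$ in every round, which is a contradiction. This proves the lower bound.

For the upper bound, independent noise needs $\tilde O(\sqrt k)$ rows. When $L<k$, apply Theorem~\ref{thm:upper} to the learner of \cite{BPS09}, whose expected predictions have regret $O(\sqrt{LT\log T})$.
\end{proof}

The $m$-sparse Boolean queries on an infinite universe have $L=\Theta(\log m)$. For them, Corollary~\ref{cor:ldim} matches the dependence on $m$ in the interactive mechanism of \cite{BR13}.

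\subsection{Applications to Conjunctions}

A random $w$-XOR system consists of independent equations $\bigoplus_{a\in S}x_a=b$, where $S$ is a uniform $w$-subset of $[d]$ and $b$ is a uniform bit.

\begin{hypothesis}\label{hyp}
For every even $w\ge4$ and every $0<\gamma<1$, no family of polynomial-size circuits has both of the following properties for all large $d$, on systems of $m=\lceil d^{w/2-\gamma}\rceil$ equations. It accepts every system in which some assignment satisfies at least $3m/4$ equations. It accepts a random system with probability at most $1/2$.
\end{hypothesis}

This is the non-uniform form of a standard hypothesis \cite{Fei02,Dan16}. Refutation is possible with $\tilde O(d^{w/2})$ equations \cite{AOW15}, and constant-degree sum-of-squares proofs fail with polynomially fewer \cite{KMOW17}.

\begin{corollary}\label{cor:hard}
Assume Hypothesis~\ref{hyp}. In each case below there is a constant $C$ such that no family of polynomial-size $(1,\frac1{2000n})$-private mechanisms is $(\alpha,\alpha)$-accurate for $Cn^2\log(2n)$ queries in all large dimensions.
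\begin{enumerate}
\item Row-wise conjunctions of even width $w\ge4$ on $\{0,1\}^d$, with $n\le d^{w/4-\gamma}$ for a fixed $0<\gamma<1$ and $\alpha=2^{-w}/96$.
\item Ordinary conjunctions of any width on $\{0,1\}^D$, with $n\le D^{1-\gamma}$ for a fixed $\gamma>0$ and a constant $\alpha=\alpha(\gamma)>0$.
\item Ordinary decision trees of depth $O(\log d)$ on $\{0,1\}^d$, with $n$ any fixed polynomial in $d$ and $\alpha=1/192$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\alpha_0=1/192$ and $T=\lceil T_0(n,\alpha_0)\rceil=O(n^2\log(2n))$. We first rule out polynomial-size mechanisms with the stated privacy that are $(\alpha_0,\alpha_0)$-accurate for $2T$ row-wise \emph{parities} of $w$ bits, when $n\le d^{w/4-\gamma}$.

Given such a mechanism, Theorem~\ref{thm:main} provides a $(T,\frac1{16})$-learner of polynomial size. For large $d$ we have $T\le m=\lceil d^{w/2-\gamma}\rceil$. Given a system of $m$ equations $(S_t,b_t)$, let $q_t$ be the parity on $S_t$ and let $\sigma_t=2b_t-1$. Feed these to the learner, restarting it every $T$ rounds and padding the last block with zero queries, on which we predict $0$. (To do so without raising the regret, give each padding round the label $-1$.) The total regret is at most $(m+T)/16\le m/8$. Accept if
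\[
\sum_{t=1}^m\sigma_t\bigl(p_t-\tfrac12\bigr)\ge\frac m8 .
\]
If $x$ satisfies $3m/4$ equations, then $\sum_t\sigma_t(q_t(x)-\frac12)\ge m/4$, so we accept. In a random system, $\sigma_t$ is uniform and independent of $p_t$ and of the past. By the Azuma--Hoeffding inequality, we then accept with probability at most $e^{-m/32}$. This contradicts Hypothesis~\ref{hyp}.

For (1), a parity of $w$ bits is a sum of $2^{w-1}$ conjunctions of width $w$. So a row-wise parity is a sum of $2^{w-1}$ row-wise conjunctions, and adding their answers gives error at most $2^{w-1}\alpha=\alpha_0$.

For (2), choose a multiple $w\ge8$ of $4$ with $w>4/\gamma$, and let $D=2d^{w/4}$. For large $d$ we have $n\le D^{1-\gamma}\le d^{w/4-1}$, so $2nd\le D$. Use attributes indexed by triples $(j,a,c)\in[n]\times[d]\times\{0,1\}$, and set any remaining attributes to zero. Encode row $j$ by setting exactly the attributes $(j,a,x_{j,a})$ to one. To impose the literal $x_a=c$ on row $j$, require attribute $(j,a,1-c)$ to be zero. This has no effect on the other rows. To give row $j$ the zero function, require both $(j,1,0)$ and $(j,1,1)$ to be zero. Every row-wise conjunction thus becomes one ordinary conjunction, and (1) applies.

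For (3), use the mechanism for dimension $2d$ and store each row's index in its last $d$ bits. Choose an even $w$ with $n\le d^{w/4-1}$ for large $d$. A decision tree of depth $\lceil\log_2n\rceil+w$ reads the index and then computes that row's parity, so the mechanism answers row-wise parities.
\end{proof}

Corollaries~\ref{cor:conjupper} and~\ref{cor:hard} together prove Theorem~\ref{thm:inf3}.

\begin{remark}
The proof of Theorem~\ref{thm:main} is unchanged if we consider only sequences with one fixed list $q_1,\dots,q_T$, and let the advice depend on that list. The analyst then applies a single function to a subset of the rows in each query, as in \cite{BDMN05}. So part (1) of Corollary~\ref{cor:hard} holds for such subset queries as well, provided that Hypothesis~\ref{hyp} holds against circuits that may depend on the left-hand sides of the equations.
\end{remark}

\section{Conclusions and Open Problems}

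For row-wise queries, and for every class that can branch on a row's index, a fast interactive mechanism that beats independent noise exists exactly when a fast agnostic online learner does. The two costs determine each other up to logarithmic factors. For these classes, the strategy that Blum and Roth used for sparse queries therefore loses essentially nothing.

Two questions remain. The first is whether the advice in Theorem~\ref{thm:main} can be removed. The second concerns classes that cannot branch on an index, above all ordinary conjunctions of constant width $w$. Do they have a polynomial-time mechanism on $d^{O(1)}$ rows, with an exponent independent of $w$? Under Hypothesis~\ref{hyp}, any such mechanism must use the fact that every row is asked the same question.

\end{document}
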